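\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand\Diff{\textup{Diff}}
\newcommand\Top{\mathit{Top}}
\newcommand\STop{\mathit{STop}}
\newcommand\del{\partial}
\newcommand\im{\mathrm{im}}
\newcommand\id{\mathrm{Id}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ind}{ind}
\newcommand\wt{\widetilde}
\newcommand\wh{\widehat}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{The derivative map for diffeomorphisms of disks:\\
Examples in all dimensions $k\geq 5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

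\begin{document}
\maketitle

\begin{abstract}
We show that for every $k\geq 5$ the derivative map
$d\colon \Diff_\del(D^k)\to\Omega^kSO_k$ is non-zero on infinitely many
homotopy groups, and that this happens at every prime $p\geq k-1$. For $k\geq 6$
the first $p$-torsion of $\pi_*SO_k$ already lies in the image of $d_*$.
Hence non-trivial vector bundles over spheres which are topologically trivial
exist in every rank $k\geq5$. We also show that, as $k$ varies, the image of
$d_*$ contains elements of every finite order. The example known before, due to
Crowley, Schick and Steimle, is an element of order two for $k=11$.

The main argument uses surgery along families of embedded graphs in the
$5$-torus, the $L$-theory of cyclic $p$-groups and the topological rigidity
of tori.
\end{abstract}

\section{Introduction}

Differentiating diffeomorphisms of the $k$-disk which are the identity near the
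boundary gives the derivative map $d\colon\Diff_\del(D^k)\to\Omega^kSO_k$, and
with it homomorphisms
\[ d_*\colon \pi_i\Diff_\del(D^k)\to\pi_{i+k}SO_k. \]
For $k\leq 3$ they vanish, because $\Diff_\del(D^k)$ is contractible
\cite{Sm,Ha}. For $n\geq k\geq 5$, smoothing theory gives
\begin{equation}\label{eq:smoothing}
\im\bigl(d_*\colon\pi_{n-k}\Diff_\del(D^k)\to\pi_nSO_k\bigr)
=\ker\bigl(\pi_nSO_k\to\pi_n\STop_k\bigr),
\end{equation}
where $\STop_k$ is the group of orientation preserving homeomorphisms of
$(\R^k,0)$, and the same holds with $SPL_k$ in place of $\STop_k$; see
\cite{B-L}, \cite[Essay V]{K-S} and \cite[\S1]{C-S-S}. So the image of $d_*$
consists of the vector bundles over spheres which are trivial as topological
$\R^k$-bundles.

Burghelea and Lashof \cite{B-L} proved that $d_*$ is zero at odd primes for
$i<k-3$, and conjectured the same at the prime $2$. Crowley, Schick and Steimle
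\cite{C-S-S} disproved the conjecture by finding an element of order two in the
image of $d_*$ for $(k,i)=(11,5)$. They also explain why $d$ is rationally
null-homotopic. Their argument depends on a particular exotic $17$-sphere, and
we know of no other pair $(k,i)$ for which $d_*$ has been shown to be non-zero.

In this paper we find infinitely many examples in every dimension $k\geq5$. Let
$\iota_k\colon S^3=SU_2\to SO_k$ be the inclusion. For an odd prime $p$, let
$\alpha_j\in\pi_{2j(p-1)+2}S^3$, $j\geq1$, be Toda's elements of order $p$
\cite[Chapter XIII]{T}; we use the same names for their suspensions. In particular,
$\alpha_1$ generates the $p$-torsion of $\pi_{2p}S^3$.

\begin{theorem}\label{thm:main}
Let $k\geq5$ and let $p\geq k-1$ be a prime. The following elements have order
$p$ and lie in the image of the derivative map
$d_*\colon\pi_{n-k}\Diff_\del(D^k)\to\pi_nSO_k$:
\begin{enumerate}
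\item[\textup{(a)}] $\iota_k\circ\alpha_1\circ\alpha_j$, in degree
$n=2p+2j(p-1)-1$, for every $j\geq 1$ prime to $p$;
\item[\textup{(b)}] $\iota_k\circ\alpha_1$, in degree $n=2p$, provided that $k\geq6$.
\end{enumerate}
\end{theorem}

Thus $k=4$ is the only dimension in which it remains undecided whether $d_*$ can
be non-zero. The smallest case of the theorem says that
$d_*\colon\pi_4\Diff_\del(D^6)\to\pi_{10}SO_6$ hits an element of order five.
More generally, $k=p+1$ gives an odd-primary example with $i=k-2$. This degree is
the lowest possible, as we explain in Section~\ref{s:cr}.

The bundles in question are explicit. Let $E_p$ be the rank $4$ vector bundle
over $S^{2p+1}$ with clutching function $\alpha_1\colon S^{2p}\to SU_2$.

\begin{corollary}\label{cor:main}
For every prime $p\geq5$, the bundle $E_p\oplus\R^2$ is trivial as a topological
and as a piecewise linear $\R^6$-bundle, whereas $E_p\oplus\R^{p-3}$ is a
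non-trivial vector bundle. For every $k\geq5$, infinitely many spheres carry a
non-trivial vector bundle of rank $k$ which is topologically trivial.
\end{corollary}

Over Moore spaces, topologically trivial vector bundles which are not linearly
trivial go back to Milnor \cite[Lemma 9.1]{M}.

Our second theorem also covers the primes $2$ and $3$, and shows that there is no
uniform bound on the exponent of the image of $d_*$.

\begin{theorem}\label{thm:orders}
There is an integer $c\geq1$ such that, for every odd $k\geq19$, the image of
$d_*\colon\pi_k\Diff_\del(D^k)\to\pi_{2k}SO_k$ contains an element whose order
$n_k$ satisfies
\[ k(k-1)\cdots(k-7)\ \big|\ c\,n_k. \]
In particular, for each $q\geq1$ this image contains an element of order $q$
whenever $k\geq 19$ and $k\equiv1 \bmod 2cq$.
\end{theorem}

Theorem~\ref{thm:orders} follows quickly from the existence of the exotic
Pontryagin classes discovered by Weiss \cite{We}, in the form proved by Krannich
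and Kupers \cite{K-K}. Theorem~\ref{thm:main} does not use these results. For it we
construct families of homotopy $5$-tori from quadratic forms over the group
rings $\Z[C_{p^r}\times\Z^2]$. The idea of probing $\STop_k$ by Wall realisation over cyclic
$p$-groups is due to Galatius and Randal-Williams \cite{G-RW}. Other sources of
the method are given in Section~\ref{s:cr}.

\section{Proofs}\label{s:proofs}

We first derive the results of the introduction from the following statement,
whose proof takes up the rest of the section.

\begin{proposition}\label{prop:divisible}
For every prime $p\geq5$, the image of $\iota_5\circ\alpha_1$ in
$\pi_{2p}\STop_5$ is divisible by every power of $p$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
Note that $p\geq5$. Write $\iota_5\circ\alpha_1=py$ in $\pi_{2p}\STop_5$. The class
$\alpha_j\in\pi_*S^{2p}$ is a suspension of order $p$, so
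$(py)\circ\alpha_j=y\circ(p\alpha_j)=0$. Next, Kupers \cite[Corollary D]{Ku} proved
that the homotopy groups of $\STop_6$ are finitely generated. An element killed by
$p$ and divisible by all powers of $p$ in such a group is zero, so
$\iota_6\circ\alpha_1$ vanishes in $\pi_{2p}\STop_6$. After stabilising,
\eqref{eq:smoothing} shows that the elements in (a) and (b) lie in the image
of $d_*$.

We must see that they are non-zero. For $p\geq k-1$ the group $SO_k$ is
$p$-locally a product of odd-dimensional spheres \cite{Se}, and $\iota_k$, which
generates $\pi_3SO_k$, is the inclusion of a factor. This settles (b), and reduces
(a) to the well-known fact that $\alpha_1\circ\alpha_j\neq0$ in $\pi_*S^3$. We
recall a proof. By Snaith's splitting \cite{Sn}, the Moore spectrum
$S^{2p-2}\cup_pe^{2p-1}$ is a $p$-local stable summand of $\Omega^2S^3$, and it carries
$H_{2p-2}(\Omega^2S^3;\F_p)\cong\F_p$. The adjoint $S^{2p-2}\to\Omega^2S^3$ of
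$\alpha_1$ is non-zero on this group, so it projects to the inclusion of the
bottom cell, up to a unit. If $\alpha_1\circ\alpha_j$ were zero, $\alpha_j$
would therefore be stably divisible by $p$. For $j$ prime to $p$ this is excluded by
the $e$-invariant \cite{Ad}.

The corollary follows from \eqref{eq:smoothing}, from (b) for $k=6$ and $k=p+1$, and
from (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orders}]
By \cite[Theorem A]{K-K} there is a class $\zeta\in\pi_{16}B\STop_6$ whose rational
Pontryagin class $p_4$ is non-zero. The group
$\pi_{15}(\Top_{19}/O_{19})\cong\pi_{15}(\Top/O)$ is finite \cite[Essay V]{K-S}.
After passing to a multiple, we may thus assume that $\zeta\oplus\R^{13}$
underlies a vector bundle $\xi$. Put $c=2|\langle p_4(\xi),[S^{16}]\rangle|$.

Let $k=2b+7\geq19$. Since $b>4$, a theorem of Barratt and Mahowald \cite{B-M}
says that a generator of $\pi_{4b}BSO$ lifts to some $\eta\in\pi_{4b}BSO_{2b+1}$.
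Stabilise $\xi$ and $\eta$ to rank $k$ and form the Whitehead product
\[ w=[\xi,\eta]\in\pi_{4b+15}BSO_k=\pi_{2k}SO_k. \]
This group is finite; let $n_k$ be the order of $w$. The product $\zeta\times\eta$ is an
$\R^k$-bundle over $S^{16}\times S^{4b}$ which extends $\xi\vee\eta$. So $w$ vanishes
in $\pi_{2k}\STop_k$ and lies in the image of $d_*$.

We estimate $n_k$ in the manner of Bott \cite{Bo}. As $[n_k\xi,\eta]=0$, there is
a vector bundle $V$ of rank $k$ over $S^{16}\times S^{4b}$ extending
$n_k\xi\vee\eta$. Stably $V=n_k\xi+\eta+\omega$, where $\omega$ is pulled back from
$S^{4m}$ and $m=b+4$. Since $k=2m-1$,
\[ 0=p_m(V)=n_k\,p_4(\xi)\,p_b(\eta)+p_m(\omega). \]
The value of $p_i$ on a generator of $\pi_{4i}BSO$ is $\pm(2i-1)!$ or
$\pm2(2i-1)!$ \cite{Ke}. Hence $k!$ divides $c\,n_k\,(k-8)!$, as claimed.
\end{proof}

We turn to Proposition~\ref{prop:divisible}. From now on we fix a prime
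$p\geq5$, and homology has coefficients in $\Z_{(p)}$ unless stated otherwise. Let
\[ K=\Omega\bigl((B\STop_5)_{(p)}\bigr) \]
be the $p$-localisation of $\STop_5$. The groups $\pi_i(\Top_5/O_5)$ are
$2$-torsion for $i\leq4$ \cite[Essay V]{K-S}, so $\pi_3K\cong\Z_{(p)}$ is generated by
$\iota_5$. We write $\Omega^3_pS^3$ for the component of maps of degree $p$.
The letter $G$ denotes a finite cyclic $p$-group, $\res$ and $\ind$ denote
restriction and induction in Wall's $L$-groups, and
\[ \theta_0=E_8\times T^2\in L^s_6(\Z[\Z^2]) \]
is the product of the generator of $L_4(\Z)$ with the $2$-torus.

\begin{lemma}\label{lem:Phi}
To each $\theta\in L_6^s(\Z[G\times\Z^2])$ one can assign a homomorphism
\[ \Phi_G(\theta)\colon H_{2p-3}(BG)\to H_{2p-3}(\Omega^3K) \]
such that the following hold.
\begin{enumerate}
\item[\textup{(i)}] For a subgroup $C\subset G$, the map $\Phi_C(\res\theta)$ is
the composite of $H_{2p-3}(BC)\to H_{2p-3}(BG)$ with $\Phi_G(\theta)$.
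\item[\textup{(ii)}] If $m$ is prime to $p$, there is a generator $e\colon S^3\to K$ of
$\pi_3K$ such that the image of $\Phi_{C_p}(\ind m\theta_0)$ contains
$(\Omega^3e)_*H_{2p-3}(\Omega^3_pS^3)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:Hurewicz}
Let $Y$ be a $3$-connected loop space and let $z\in\pi_{2p}Y$. If the Hurewicz
image of $z$ is divisible by $p^s$, then so is $z$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:divisible}]
Let $G$ be cyclic of order $p^{s+1}$. For cyclic groups of odd order the
multisignature gives an isomorphism
$L^s_4(\Z[G])[\frac12]\cong RO(G)[\frac12]$, compatible with restriction
\cite[\S13A]{Wa}. The map $RO(G)\to RO(C_p)$ is onto. So for some power $m$ of $2$
the element $\ind(mE_8)\in L_4^s(\Z[C_p])$ is a restriction from $G$. Multiplying by
$T^2$, we find $\theta\in L_6^s(\Z[G\times\Z^2])$ with
$\res\theta=\ind m\theta_0$.

The image of $H_{2p-3}(BC_p)=\Z/p$ in $H_{2p-3}(BG)=\Z/p^{s+1}$ consists of
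multiples of $p^s$. By Lemma~\ref{lem:Phi}, every element of
$(\Omega^3e)_*H_{2p-3}(\Omega^3_pS^3)$ is thus divisible by $p^s$ in
$H_{2p-3}(\Omega^3K)$. As $\Omega^3e$ is a loop map, we can translate this
statement to the base components. The base component of $\Omega^3K$ is $\Omega^3Y$,
where $Y$ is the $3$-connected cover of $K$. Hence the Hurewicz image of
$e\circ\alpha_1$ in $H_{2p-3}(\Omega^3Y)$ is divisible by $p^s$. By homology
suspension the same holds in $H_{2p}(Y)$, and Lemma~\ref{lem:Hurewicz} shows that
$e\circ\alpha_1$ is divisible by $p^s$ in $\pi_{2p}K$. This element is a unit
multiple of $\iota_5\circ\alpha_1$. Finally, for an element killed by $p$,
divisibility by $p^s$ is unaffected by $p$-localisation.
\end{proof}

Lemmas~\ref{lem:Phi} and~\ref{lem:Hurewicz} are still to be proved, and we begin
with the second.

\begin{proof}[Proof of Lemma \ref{lem:Hurewicz}]
Suppose that $z$ is not divisible by $p^s$, and choose
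$\chi\colon\pi_{2p}Y\to\Z/p^s$ with $\chi(z)\neq0$. Let $P$ be the Postnikov
section of $Y$ with homotopy in degrees at most $2p-1$, and let
$\kappa\in H^{2p+1}(P;\Z/p^s)$ be the image under $\chi$ of the next $k$-invariant.
It suffices to show that $\kappa=0$, for then $\chi$ factors through the Hurewicz
map.

Let $r$ be a primitive root modulo $p$ and let $\psi$ be the $r$-th power map of $Y$. It
acts by $r$ on all homotopy groups, so $\psi^*\kappa=r\kappa$. If $A$ is finitely
generated and $i\geq4$, then in degrees at most $2p+1$ the algebra
$H^*(K(A,i);\F_p)$ is generated by classes of degrees $i$ and $i+1$. Multiplication
by $r$ on $A$ multiplies these classes by $r$. So for $j\leq2p+1$ it acts diagonalisably on
$H_j(K(A,i);\F_p)$, with eigenvalues $r^a$ where $ai\leq j\leq a(i+1)$. By taking
direct limits, this holds for every abelian group $A$.

Now use the Serre spectral sequences of the Postnikov tower of $P$, in which
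$4\leq i\leq 2p-1$. The exponents occurring in total degree $2p+1$ satisfy
$4a\leq2p+1\leq2pa$, and so $2\leq a\leq p-1$. Therefore a power of
$\prod_{a=2}^{p-1}(\psi^*-r^a)$ annihilates $H^{2p+1}(P;\F_p)$, and a higher power
annihilates $H^{2p+1}(P;\Z/p^s)$. This operator multiplies $\kappa$ by a unit, so
$\kappa=0$.
\end{proof}

To define $\Phi_G(\theta)$ we will realise $\theta$ by a link in a thickened graph,
embed the $G$-cover of the thickened graph into $T^5$ in many ways, and do surgery.
We first describe the space of embeddings.

A \emph{$G$-track} is a finite connected directed graph $\Gamma$ with a
homomorphism $\pi_1\Gamma\to G\times\Z$, such that every vertex carries two loops
with values $(0,0)$ and $(0,1)$. We call these the \emph{standard loops}. Recording also
the signed length of a closed path gives a homomorphism
\[ \rho\colon\pi_1\Gamma\to\Pi:=G\times\Z^2. \]
A \emph{map of tracks} sends vertices to vertices and directed edges to directed
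edges, and commutes with $\rho$. A \emph{rose} is a track with one vertex.

Call an affine map \emph{rectilinear} if its linear part is diagonal with
positive entries, and let $I=[0,1]$. A \emph{thickening} $Z$ of $\Gamma$ is made from a block
$[-\delta,\delta]\times I^4$ for each vertex and a tube
$[\delta,1-\delta]\times I^4$ for each edge, for some $0<\delta<\frac12$. The initial end of a tube is
attached to the face $\{\delta\}\times I^4$ of the block of its initial vertex,
and its terminal end to the face $\{-\delta\}\times I^4$ of the block of its terminal vertex. The
attaching maps are disjoint rectilinear embeddings into the interiors of these
faces. Thus $Z\simeq\Gamma$ is a $5$-dimensional $1$-handlebody, and the first coordinate
defines a map $Z\to S^1=\R/\Z$.

A smooth map from $Z$, or from a cover of $Z$, to another thickening or to
$S^1\times\R^4$ is \emph{level} if it commutes with the maps to $S^1$ and is
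rectilinear on each slice $\{t\}\times I^4$. The derivative of a level map lies in the
convex group of triangular matrices with positive diagonal. So the coordinates
define a framing of $Z$, and level maps preserve framings up to a canonical
homotopy.

A map of tracks $\Gamma\to\Gamma'$ is realised by a level embedding $Z\to Z'$
whenever the blocks of $Z$ are shorter than those of $Z'$. Indeed, place the blocks of
$Z$ disjointly in the prescribed blocks of $Z'$, draw the cores of the tubes as disjoint
arcs transverse to the slices, using general position, and thicken them by small
cubes.

Let $\wh Z\to Z$ be the principal $(G\times\Z)$-cover given by the track, and put
$\wt Z=\wh Z/\Z$. Let $\Z$ act on $\R^4$ by translating the first coordinate, and
define
\[ X(Z)=\{\,\Z\text{-equivariant level embeddings }\wh Z\to S^1\times\R^4\,\}. \]
The group $G$ acts freely on $X(Z)$. We fix a coordinatewise increasing embedding
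$\R^3\subset T^3$. Then each $x\in X(Z)$ descends to an embedding
\[ x\colon\wt Z\to T^2\times\R^3\subset T^5, \]
which on fundamental groups is given by the restriction of $\rho$.

We say that a connected free $G$-space $X$ is \emph{good} if, for
$0<t\leq2p-3$, the $G$-module $H_t(X)$ is torsion free and cohomologically
trivial, and is zero when $t$ is odd. For a good space the classifying map induces an
isomorphism
\begin{equation}\label{eq:good}
H_{2p-3}(X/G)\xrightarrow{\ \cong\ }H_{2p-3}(BG).
\end{equation}
To see this, consider the spectral sequence $E^2_{s,t}=H_s(G;H_tX)$. Its only
non-zero term in total degree $2p-3$ is the finite group $H_{2p-3}(BG)$. The only
possible target of a differential on this term is $H_{2p-4}(X)_G$. That group is torsion free,
since the norm identifies it with $H_{2p-4}(X)^G$.

\begin{lemma}\label{lem:good}
For every thickening $Z$ of a $G$-track, the space $X(Z)$ is good.
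\end{lemma}

\begin{proof}
In this proof homotopy groups are localised at $p$. For a finite set $S$ let
$F(S)$ be the space of tuples $(x_i)_{i\in S}$ of points of $\R^4$ lying in distinct
$\Z$-orbits. Forgetting $x_i$ is a fibre bundle $F(S)\to F(S\setminus i)$
\cite{F-N}. It has a section, given by placing $x_i$ beyond all other points in the last
coordinate. Its fibre is homotopy equivalent to a wedge of $3$-spheres indexed by
$(S\setminus i)\times\Z$. In particular $F(S)$ is $2$-connected. Let $t_i$ be the
homeomorphism of $F(S)$ which translates $x_i$ by $1\in\Z$. We need three facts.

\smallskip
(1) \emph{For $j\leq2p-1$ the group $\pi_jF(S)$ is a free $\Z_{(p)}$-module, and it is
zero if $j$ is even.} By Hilton's theorem \cite{Hi} it is a sum of groups
$\pi_jS^{2w+1}$, one for each basic Whitehead product of weight $w\geq1$ in one of
the successive fibres. These groups have no $p$-torsion for $j<2p$.

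\smallskip
(2) \emph{If $S$ is a free $G$-set and $j\leq2p-2$, then the $G$-module $\pi_jF(S)$ is induced from
the trivial group.} Forgetting $x_i$ and applying the section
defines an idempotent $\varepsilon_i$ of $\pi_jF(S)$. These idempotents are permuted
by $G$. They commute, because the space of pairs of points in distinct orbits in a half space is connected. Hence
$\pi_jF(S)=\bigoplus_{T\subset S}P_T$, where $\varepsilon_i$ acts on $P_T$ by $0$
for $i\in T$ and by $1$ for $i\notin T$. The group $P_T$ injects into $\pi_jF(T)$,
and its image is killed by forgetting any one point of $T$. An element of the
image thus lies in the fibre of $F(T)\to F(T\setminus i)$, and its Hilton
decomposition only involves products containing a sphere from each of the $|T|-1$
families. So $P_T\neq0$ implies $T\neq\emptyset$ and $j\geq2|T|-1$, and hence
$0<|T|<p$. The $p$-group $G$ permutes such subsets freely.

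\smallskip
(3) \emph{No non-zero element of $\pi_jF(S)\otimes\F_p$ is fixed by all the $t_i$.}
By induction on $|S|$, a fixed element lies in the summand given by the fibre of
$F(S)\to F(S\setminus i)$. There it is carried by a finite subwedge. A high power
of $t_i$ moves this subwedge to one having no sphere in common with it, so the
element is zero.

\smallskip
Now let $V$ and $A$ be the free $G$-sets of blocks and of tubes of $\wt Z$, and choose
lifts of their elements to $\wh Z$, equivariantly for $G$. Restriction of embeddings to the blocks is
a fibration with total space $X=X(Z)$. Its base is equivalent to $F(V)$, by taking
centres. The extensions over the tubes form a space of paths with prescribed end points in a
space of configurations of cubes equivalent to $F(A)$. So $X$ is the homotopy
equaliser of the maps $\del_0,\del_1\colon F(V)\to F(A)$ which record the initial and
the terminal ends of the tubes. It follows that $X$ is non-empty and simply connected,
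and that there is an exact sequence of $G$-modules
\[ \pi_{j+1}F(V)\xrightarrow{\del_0-\del_1}\pi_{j+1}F(A)\to\pi_jX\to
\pi_jF(V)\xrightarrow{\del_0-\del_1}\pi_jF(A). \]
Given $v\in V$, choose the standard loop with value $(0,1)$ at $v$ and the one with
value $(0,0)$ at every other element of $V$. Forgetting all other tubes gives a map
$F(A)\to F(V)$ whose composites with $\del_0$ and $\del_1$ are homotopic to the
identity and to $t_v$. By (3), $\del_0-\del_1$ is therefore injective modulo $p$. By (1),
in degrees at most $2p-1$ it is injective with torsion free cokernel. So for
$j\leq2p-3$ the group $\pi_jX$ is torsion free and vanishes for odd $j$. By (2) it is
the cokernel of an injection of induced modules. Consequently
$\pi_jX\otimes M$ is cohomologically trivial for every torsion free $G$-module $M$.

If $M$ is a torsion free $\Z_{(p)}$-module, then in degrees below $2p$ the homology
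of $K(M,2i)$ is the symmetric algebra on $M$. The Serre spectral sequences of the
Postnikov tower of $X$ therefore collapse in our range, for parity reasons. For
$0<t\leq2p-3$ we obtain a finite $G$-invariant filtration of $H_t(X)$. Its quotients
vanish for odd $t$, and for even $t$ they are sums of non-empty tensor products of modules
$\mathrm{Sym}^a(\pi_{2i}X)$ with $0<a<p$. Each of these symmetric powers is a summand
of a tensor power. So the quotients are torsion free and cohomologically trivial, and
the same is then true of $H_t(X)$.
\end{proof}

Next we describe the surgeries. Write $\pi=\pi_1Z$, which is a free group. A \emph{link}
$\ell\subset Z$ is an ordered finite collection of disjointly embedded oriented
$2$-spheres in the interior of $Z$, with paths to the base point. Their normal bundles are
trivial, and have unique oriented framings up to homotopy because $\pi_2SO_3=0$. Let
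$Z_\ell$ be the result of surgery on $\ell$ and let $U_\ell$ be the trace. Since $Z$ is aspherical,
$\pi_3U_\ell$ is a free $\Z[\pi]$-module with a basis given by the handles. We write
$\lambda(\ell)$ for the matrix of the equivariant intersection form in this basis.
It is \emph{even}, by which we mean that it has the form $B-B^*$, where $B^*$ is the
conjugate transpose. Every even matrix occurs. This is Wall's construction
\cite[proof of Theorem 5.8]{Wa}, which realises given intersection and
self-intersection numbers by a regular homotopy of a trivial link, and does not need
the form to be non-singular.

\begin{lemma}\label{lem:links}
The diffeomorphism type of $Z_\ell$ relative to $\del Z$ depends only on
$\lambda(\ell)$. It is unchanged by adding a hyperbolic plane to $\lambda(\ell)$, and
by changing the basis by an elementary matrix or by a diagonal matrix with entries
in $\pm\pi$.
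\end{lemma}

\begin{proof}
Suppose that $\lambda(\ell)=\lambda(\ell')$. The components of $\ell\times0$ and
$\ell'\times1$ bound immersed $3$-disks in the two halves of $Z\times I$. Tubing
corresponding disks together along the base paths gives an immersed concordance from
$\ell$ to $\ell'$, with intersection matrix $\pm(\lambda(\ell)-\lambda(\ell'))=0$. Its
self-intersection numbers $\mu\in\Z[\pi]/\{a+\bar a\}$ satisfy $\mu-\bar\mu=0$. As
$\pi$ has no $2$-torsion, they are multiples of $1$ and can be removed by adding local
kinks. The Whitney trick in the $6$-manifold $Z\times I$ now gives an embedded
concordance. In codimension three, concordance implies ambient isotopy \cite{Hu}, and the
first claim follows.

The changes of basis are realised by handle slides and by changes of orientations
and base paths, none of which alters the trace. A hyperbolic plane is realised by a
Hopf link in a small ball, and surgery on it is a connected sum with the standard
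sphere $S^5$.
\end{proof}

Suppose now that $\rho\lambda(\ell)$ is invertible over $\Z[\Pi]$. Then $Z_\ell$
carries two canonical structures. Firstly, $Z$ is aspherical and
$\pi_1\del Z\cong\pi_1Z_\ell\cong\pi$. So the identity of $\del Z$ extends to a map
$Z_\ell\to Z$, which is unique up to homotopy relative to the boundary.

Secondly, define a \emph{$p$-framing} of an oriented vector bundle of rank $5$ to be a
null-homotopy of its classifying map to $(BSO_5)_{(p)}$. We claim that the framing along
$\del Z$ extends to a $p$-framing of $Z_\ell$, uniquely up to homotopy, and that the
same holds stably. The only non-zero homotopy group of $(BSO_5)_{(p)}$ in degrees at most $7$ is
$\pi_4$, and it is stable. The obstruction to existence vanishes, because $U_\ell$ is
obtained from $Z\times I$ by attaching $3$-handles and so the stable framing extends
over it. The choices are parametrised by $H^3(Z_\ell,\del Z)\cong H_2(Z_\ell)$. This
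group is the cokernel of the augmentation of $\lambda(\ell)$, which is zero.

Let $\wt Z_\ell$ be the $G$-cover of $Z_\ell$. For $x\in X(Z)$ put
\[ E_x=\bigl(T^5\setminus x(\mathrm{int}\,\wt Z)\bigr)\cup_{\del\wt Z}\wt Z_\ell. \]
These manifolds form a $G$-equivariant smooth fibre bundle over $X(Z)$, and hence a
bundle $E\to B:=X(Z)/G$. (Where necessary we replace $B$ by a CW approximation.) The two
structures on $Z_\ell$ give a $p$-framing of the vertical tangent bundle of $E$, and a map
$h\colon E\to B\times T^5$ over $B$ which has degree one on the fibres.

The map $h$ is a fibre homotopy equivalence. Indeed, $E_x$ is obtained by surgery on
$2$-spheres in $T^5$, so $h$ is an isomorphism on the fundamental groups of the fibres. The
preimage of $x(\wt Z)$ in $\R^5$ is the $(G\times\Z^5)$-cover of $Z$ determined by $\rho$. So the
intersection form of the trace is obtained from $\rho\lambda(\ell)$ by extending scalars to
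$\Z[G\times\Z^5]$ and restricting them to $\Z[\Z^5]$, and it is non-singular. The
kernel and cokernel of its adjoint make up the reduced integral homology of the
universal cover of $E_x$, which is therefore contractible.

We now use the topological rigidity of tori \cite[Essay V, Appendices B and C]{K-S},
\cite[\S15A]{Wa}: a homotopy equivalence from a compact manifold to
$T^j\times I^{5-j}$ which is a homeomorphism on the boundary is homotopic, relative to
the boundary, to a homeomorphism.

\begin{lemma}\label{lem:torus}
Let $E\to B$ be a bundle of closed $5$-manifolds over a CW complex and let
$h\colon E\to B\times T^5$ be a fibre homotopy equivalence. Then the vertical tangent
microbundle of $E$ has a preferred homotopy class of topological trivialisations. It
is natural under pull-backs and bundle isomorphisms, and depends only on the fibre
homotopy class of $h$. If $h$ is a homeomorphism, it is the trivialisation pulled back from $T^5$.
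\end{lemma}

\begin{proof}
Pull back the cover $\R^5\to T^5$ to obtain a cover $E'\to E$ and an equivariant map
$h'\colon E'\to\R^5$. The first projection $\tau=(E'\times_BE')/\Z^5\to E$, with the
diagonal section, represents the vertical tangent microbundle. Define
$\Delta_h\colon\tau\to\R^5$ by $\Delta_h[x,y]=h'(y)-h'(x)$. We consider maps
$\tau\to\R^5$ which send the section to $0$, are homeomorphisms on the fibres, and have
bounded distance from $\Delta_h$ over every finite subcomplex of $B$. This condition
is unaffected by a fibre homotopy of $h$. If $h$ is a homeomorphism, then $\Delta_h$
itself satisfies it. By rigidity, such trivialisations therefore exist when the base is a disk.

Over a compact base, two of them differ by a family of homeomorphisms $g$ of $(\R^5,0)$
at uniformly bounded distance from the identity. The Alexander isotopy
$g_t(v)=t\,g(v/t)$, $g_0=\id$, contracts this family through families of the same kind.
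Induction over the cells of $B$ now gives existence, and uniqueness up to homotopy. The
other assertions follow from uniqueness.
\end{proof}

Our bundle $E$ thus has both a $p$-framing and a topological trivialisation. Their
difference is a map
\[ f\colon B\times T^5\simeq E\to K. \]
We restrict it to $B\times\{*\}\times T^3$ to obtain a map $B\to\mathrm{Map}(T^3,K)$. Collapsing the
complement of the cube $I^3\subset\R^3\subset T^3$ gives a map
$\Omega^3K\to\mathrm{Map}(T^3,K)$. This has a left homotopy inverse, because $K$ is a loop
space and the top cell splits off $\Sigma(T^3_+)$. We fix one such inverse, and obtain
$\phi\colon X(Z)/G\to\Omega^3K$. By Lemma~\ref{lem:good} and \eqref{eq:good}, $\phi$
induces a homomorphism
\[ \Phi(Z,\ell)\colon H_{2p-3}(BG)\to H_{2p-3}(\Omega^3K). \]
For fixed $Z$ it depends only on $Z_\ell$ up to diffeomorphism relative to the boundary,
since the two structures on $Z_\ell$ are unique.

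\begin{lemma}\label{lem:invariance}
If $\rho\lambda(\ell)$ and $\rho\lambda(\ell')$ are the matrices of simple quadratic
forms representing the same element of $L^s_6(\Z[\Pi])$, then
$\Phi(Z,\ell)=\Phi(Z',\ell')$.
\end{lemma}

\begin{proof}
Let $j\colon Z_1\to Z_2$ be a level embedding which realises a map of tracks, and let
$\ell_1\subset Z_1$ be a link with $\rho\lambda(\ell_1)$ invertible. A lift of $j$ to
the covers induces a $G$-map $X(Z_2)\to X(Z_1)$. It pulls back the bundle for
$(Z_1,\ell_1)$ to the bundle for $(Z_2,j\ell_1)$, compatibly with the $p$-framings and the maps
$h$. Hence
\begin{equation}\label{eq:natural}
\Phi(Z_1,\ell_1)=\Phi(Z_2,j\ell_1).
\end{equation}

Every track maps to a rose: represent its homomorphism to $G\times\Z$ by a cellular
cocycle, and send each edge to a petal with the same value. By \eqref{eq:natural} we may
therefore assume that $Z=Z'$ is a thickening of a rose $R$ for which
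$\rho\colon\pi\to\Pi$ is onto. After adding hyperbolic planes, the two forms over
$\Z[\Pi]$ are isomorphic by a product of elementary matrices and diagonal matrices with
entries in $\pm\Pi$. These matrices lift to $\Z[\pi]$. So by Lemma~\ref{lem:links} we may
also assume that $\rho\lambda(\ell)=\rho\lambda(\ell')$.

Consider the fibre product $Q=\pi\times_\Pi\pi$. We claim that there is an even matrix over
$\Z[Q]$ whose two projections are $\lambda(\ell)$ and $\lambda(\ell')$. The map
$\Z[Q]\to\Z[\pi]\times_{\Z[\Pi]}\Z[\pi]$ is onto, because its image contains the diagonal,
and contains $(0,g-g')$ whenever $\rho(g)=\rho(g')$. This deals with the entries above
the diagonal. For diagonal entries $a-\bar a$ and $a'-\bar a'$, the element $\rho(a-a')$ is
self-conjugate. As $\Pi$ has no $2$-torsion, it lifts to a self-conjugate element of
$\Z[\pi]$. Adding this lift to $a'$ arranges that $\rho(a)=\rho(a')$, and the claim follows.

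Since $\Pi$ is abelian, the kernel of $\rho$ is normally generated by finitely many
elements $uv^{-1}$, where $u$ and $v$ are non-empty positive words in the petals of $R$.
The words $u$ and $v$ have the same length, because $\rho$ records length. The group $Q$
is generated by the diagonal and these pairs $(u,v)$. Form a graph $\Gamma''$ from $R$ by
attaching at the vertex a directed cycle of length $|u|$ for each pair $(u,v)$, and
then attaching two loops at each new vertex. There are two maps $\Gamma''\to R$ which are the identity on $R$ and
send each new pair of loops to the standard loops. The first sends each cycle to its word
$u$, and the second sends it to its word $v$. They induce the same track structure on $\Gamma''$,
and together they induce a surjection $\pi_1\Gamma''\to Q$.

Choose a thickening $Z''$ of $\Gamma''$ with short blocks, and level embeddings
$j_1,j_2\colon Z''\to Z$ realising the two maps. Lift the even matrix over $\Z[Q]$ to an
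even matrix over $\Z[\pi_1Z'']$, and realise it by a link $\ell''$. Then
$\lambda(j_1\ell'')=\lambda(\ell)$ and $\lambda(j_2\ell'')=\lambda(\ell')$.
Lemma~\ref{lem:links} and \eqref{eq:natural} give
$\Phi(Z,\ell)=\Phi(Z'',\ell'')=\Phi(Z,\ell')$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Phi}]
Represent $\theta$ by a simple quadratic form on a based free module. Choose a thickened
track $Z$ with $\rho$ onto, and a link $\ell$ such that $\rho\lambda(\ell)$ is the matrix
of the form. Put $\Phi_G(\theta)=\Phi(Z,\ell)$. By Lemma~\ref{lem:invariance} this is well
defined, and it may be computed from any pair $(Z,\ell)$ realising $\theta$, whether or not $\rho$ is
onto.

(i) The cover $\wt Z/C$ of $Z$ is a thickening of a $C$-track, and the preimage of $\ell$
in it realises $\res\theta$. The space $X(\wt Z/C)$ is $X(Z)$ with the action restricted to
$C$, and the bundle over $X(Z)/C$, with its structures, is pulled back from $X(Z)/G$.
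This proves (i).

(ii) Let $Z_0$ be a thickening of the rose which has only the two standard loops. Put
$N=T^2\times I^3$, and choose a point of $X(Z_0)$, for the trivial group, which gives an
embedding $x_0\colon Z_0\to\mathrm{int}\,N$. It is onto on fundamental groups. So we
can lift a quadratic form representing $m\theta_0$ to $\Z[\pi_1Z_0]$ and carry out
Wall's construction inside $Z_0$. We obtain a link $\ell\subset Z_0$ such that the trace
$W$ of the surgery on $N$ has a normal map to $N\times I$ with surgery obstruction
$m\theta_0$. By rigidity, the homotopy equivalence $N_\ell\to N$ at its upper end is
homotopic relative to the boundary to a homeomorphism $g$. The difference between the
$p$-framing of $N_\ell$ and the trivialisation given by $g$ is a map
$f_0\colon(N,\del N)\to(K,*)$. Let $e\in\pi_3K$ be its restriction to $\{*\}\times I^3$.

We check that $e$ is a generator. Use $g$ to glue $W$ to a copy of $N\times I$ along
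their boundaries. This gives a closed topological manifold $\overline W$ with a normal
map to $T^2\times S^4$, whose obstruction is $mE_8\times T^2$. Let
$\omega\in H^2(\overline W)$ be the pull-back of the orientation class of $T^2$. The
signature formula for the codimension two part of the surgery obstruction
\cite[\S13B]{Wa} gives
\[ \bigl\langle\tfrac13p_1(\overline W)\cup\omega,[\overline W]\bigr\rangle=\pm8m. \]
The stable $p$-framing of $\del W$ extends over $W$, by the uniqueness of the stable $p$-framing
on $(Z_0)_\ell$. So the stable tangent bundle of $\overline W$ is obtained, $p$-locally, from two
trivial bundles by clutching with $f_0$ along $N_\ell\subset\del W$. If $\sigma p_1\in H^3(K)$ denotes the cohomology
suspension of $p_1\in H^4(B\STop;\Z_{(p)})$, it follows that
\[ \langle\sigma p_1,e\rangle=\pm\langle f_0^*\sigma p_1\cup\omega,[N,\del N]\rangle=\pm24m. \]
This is a unit in $\Z_{(p)}$, so $e$ generates $\pi_3K$.

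Now regard $Z_0$ as a thickened $C_p$-track, with $\wt Z_0=C_p\times Z_0$. Then $\ell$
realises $\ind m\theta_0$. Let $\mathcal C=\mathcal C_3(p)$ be the space of
$p$ little $3$-cubes $c_i\colon I^3\to I^3$, indexed by $i\in C_p$. There is a $C_p$-map
\[ \mathcal C\to X(Z_0),\qquad(c_i)\mapsto\coprod_i(\id_{T^2}\times c_i)\circ x_0. \]
Over $\mathcal C/C_p$, the fibres of $E$ are obtained from $T^5$ by replacing each
$T^2\times c_i(I^3)$ by a copy of $N_\ell$. Applying $g$ to these copies gives a
fibrewise homeomorphism to the product bundle, which is fibre homotopic to $h$. By
Lemma~\ref{lem:torus} we may use it to compute $f$. Thus $f$ is given by $f_0$ on each
$T^2\times c_i(I^3)$ and is constant elsewhere. Hence the restriction of $\phi$ to
$\mathcal C/C_p$ is homotopic to the composite
\[ \mathcal C/C_p\xrightarrow{\ \gamma\ }\Omega^3_pS^3\xrightarrow{\ \Omega^3e\ }\Omega^3K, \]
where $\gamma$ is the usual collapse map.

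It remains to see that $\gamma$ is onto on $H_{2p-3}$. By the Hurewicz theorem,
$H_{2p-3}(\Omega^3_pS^3)\cong(\pi_{2p}S^3)_{(p)}=\Z/p$, so it is enough to show that
$\gamma_*\neq0$. The homology of $\mathcal C$ is torsion free and concentrated in even
degrees, and $H_{2j}(\mathcal C)$ is a direct sum indexed equivariantly by the partitions
of $C_p$ into $p-j$ blocks \cite[Chapter III]{C-L-M}. For $0<j<p-1$ these partitions are
permuted freely, so $\mathcal C$ is good and \eqref{eq:good} applies. The stabilisation of
$\gamma$ factors as $\mathcal C/C_p\to BC_p\to Q_pS^0$. In mod $p$ homology, the second map
sends the generator in degree $2p-3$ to a unit multiple of the Dyer--Lashof class
$\beta Q^1[1]$, which is non-zero \cite[Chapter I]{C-L-M}. So $\gamma_*\neq0$, and (ii) is proved.
\end{proof}

This completes the proof of Proposition~\ref{prop:divisible}, and hence of
Theorem~\ref{thm:main}.

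\section{Concluding remarks}\label{s:cr}

We end with comments on the sharpness of the results, on the origins of the method, and on
what is left open.

\medskip\noindent\textbf{1.}
At odd primes $d_*$ vanishes for all $i\leq k-3$ and $k\geq5$. To see this, invert $2$ and let
$z\in\pi_nSO_k$ be topologically trivial, with $n\leq2k-3$. Then $z$ is stably trivial,
because $\pi_nSO$ is now torsion free and $SO\to\STop$ is a rational equivalence. If $k$
is even, then $z$ comes from $SO_{k-1}$, because the projection $SO_k\to S^{k-1}$ factors
through $\STop_k$. For odd $l$ the space $SO/SO_l$ is $2l$-connected away from $2$, so
$\pi_nSO_l\to\pi_nSO$ is injective for $n\leq2l-1$. Taking $l=k$ or $l=k-1$ gives $z=0$.
Theorem~\ref{thm:main}(b) shows that this range cannot be extended when $k=p+1$ for a prime $p\geq5$.
None of our examples lies in the range $i<k-3$ of the Burghelea--Lashof conjecture; in
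particular they do not include the example of \cite{C-S-S}.

\medskip\noindent\textbf{2.}
Galatius and Randal-Williams \cite{G-RW} use Wall realisation and the multisignature to
construct actions of cyclic $p$-groups on euclidean spaces, and with these they detect
cohomology classes of $B\Top_k$. We replace group actions by the spaces $X(Z)/G$, which
resemble $BG$ only in the weak sense of \eqref{eq:good}. In return our families are framed,
so they map to a loop space and give information on homotopy groups. Surgery along embedded
graphs was used by Watanabe \cite{Wt} to construct families of disks. Lemma~\ref{lem:torus}
is a form of Kirby's torus trick \cite{Ki}, and homotopy tori such as $N_\ell$ are familiar
from \cite{K-S}. The description of $\alpha_1$ by means of $C_p$ is the first case of the
Kahn--Priddy theorem \cite{K-P}. The generators of the fibre product in the proof of
Lemma~\ref{lem:invariance} are those of Mihailova's construction.

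\medskip\noindent\textbf{3.}
The proof of Lemma~\ref{lem:good} uses that the slices of $Z$ are $4$-dimensional, so that
the configuration spaces $F(S)$ are built from $3$-spheres. For $k=4$ they would be built from
$2$-spheres. Both the parity argument and the bound $|T|<p$ then fail, quite apart from the
difficulties of surgery in that dimension. We have no result for $\Diff_\del(D^4)$.

\medskip\noindent\textbf{4.}
The hypothesis $k\geq6$ in Theorem~\ref{thm:main}(b) enters only through Kupers' finiteness
theorem, which does not cover $\STop_5$. By Proposition~\ref{prop:divisible}, the following
statement would be a consequence of finite generation of $\pi_{2p}\STop_5$.

\begin{conjecture}
For every prime $p\geq5$, the bundle $E_p\oplus\R$ is trivial as a topological
$\R^5$-bundle.
\end{conjecture}

\end{document}
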